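# Polynomial spectral gaps for random covers of noncompact surfaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be a complete, connected, noncompact smooth Riemannian surface whose fundamental group $\Gamma$ is finitely generated, hence free of some rank $r$. Let $\lambda_0$ be the bottom of the spectrum of the universal cover $\widetilde X$. A uniformly random homomorphism $\Gamma\to\mathbf S_n$ defines a degree-$n$ cover $X_n$.

Call a function on $X_n$ *new* if its sum over every fibre vanishes. Let $\lambda_{\rm new}$ be the bottom of the spectrum of the Laplacian on new functions. Below $\lambda_{\rm new}$, the spectra of $X_n$ and $X$ agree with multiplicities. "A.a.s." means with probability tending to $1$ as $n\to\infty$.

**Previous results.** For each fixed $\varepsilon>0$, the bound $\lambda_{\rm new}>\lambda_0-\varepsilon$ holds a.a.s. in the following cases:

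- finite-area hyperbolic surfaces (Hide–Magee [HM], using Bordenave–Collins [BC]);
- geometrically finite surfaces of pinched negative curvature (Moy [M]);
- surfaces with curvature bounded below (Ballmann–Mondal–Polymerakis [BMP], who also treat higher dimensions).

For finite-area hyperbolic $X$, the best rate I know is Hide's $\varepsilon=c(\log\log\log n)^2/\log\log n$ [H]. Shen–Wu [SW] obtain $c/\log n$ in the related Brooks–Makover model. A polynomial rate is known for *closed* hyperbolic surfaces [HMT]. I know of no rate in variable curvature. For Schottky surfaces of constant curvature, the resonance gap of [CMN] is stronger than the theorems below.

**New results.** The first theorem gives a polynomial rate with a universal exponent and needs no curvature hypothesis.

**Theorem A.** For every $X$ as above and every $\delta>0$, there is $C$ such that
$$\mathbb P(\lambda_{\rm new}<\lambda_0-\varepsilon)\le C\varepsilon^{-52-\delta}n^{-1}\qquad(0<\varepsilon<1,\ n\ge2).$$
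In particular, $\lambda_{\rm new}\ge\lambda_0-n^{-1/53}$ a.a.s.

The second theorem reaches the Tracy–Widom exponent.

**Theorem B.** Let $X$ be geometrically finite without cusps, with curvature $-b^2\le K\le-1$. Let $\rho$ be the distance to the convex core. Assume that for some $c>0$,
$$\int|\nabla u|^2-\lambda_0|u|^2\ \ge\ c\int e^{-\rho/2}|u|^2\tag{$*$}$$
for all $u\in C_c^\infty(X)$ supported outside some fixed compact set. Then for every $\delta>0$, a.a.s.
$$\lambda_{\rm new}\ge\lambda_0-n^{-2/3+\delta}.$$

Condition $(*)$ holds if the essential spectrum of $X$ starts strictly above $\lambda_0$. It also holds if $K\le-4\lambda_0$ outside a compact set, for example if $K=-b^2$ there. In that case Riccati comparison shows that $\rho^{1/2}e^{-\sqrt{\lambda_0}\rho}$ is a supersolution of $\Delta-\lambda_0-\frac1{8\rho^2}$ for large $\rho$.

Theorem B follows from a statement about random permutations. Let $S$ consist of free generators of $\Gamma$ and their inverses, and let $o$ be the identity. For functions on a right $\Gamma$-set, put $U_\gamma\xi(x)=\xi(x\gamma)$.

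**Theorem C.** Let $r\ge2$. Let $a_0$ be a bounded self-adjoint operator on a separable Hilbert space $\mathcal H$, and let $a_s=a_{s^{-1}}^*$ ($s\in S$) be Hilbert–Schmidt. Put $H=a_0+\sum_s a_sU_s$. Suppose that $H\ge0$ on $\ell^2(\Gamma;\mathcal H)$, and that its resolvent $T_t=(H+t)^{-1}$ there satisfies
$$\|T_t^2(o,o)\|\le Ct^{-1/2}\qquad(t>0).$$
Then for every $\delta>0$, a.a.s. $H\ge-n^{-2/3+\delta}$ on the mean-zero functions $[n]\to\mathcal H$.

For comparison, the general rate in [CGV] for polynomials in random permutations is $(\log n/n)^{1/6}$. The exponent $2/3$ is known, and optimal, for random regular graphs [HMY]. See [HX] for local laws on random lifts of graphs. I do not prove that $2/3$ is optimal for surfaces, and I do not obtain it in the presence of cusps.

**Borrowed ideas.** The use of switchings to estimate Green functions follows [BHY, HMY]. The non-backtracking variables in §4 are in the spirit of [BC]. The differential inequality in §5 follows Gouëzel–Lalley [GL].

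Beyond standard facts, I use one external result, and only for Theorem A.

**Theorem** ([CGTV, §3.3])**.** Let $r\ge2$. Let $P\in M_D(\mathbb C)\otimes\mathbb C[\Gamma]$ be self-adjoint, of degree at most $d$, with norm at most $M$ in every unitary representation. Let $P_n$ be its action on mean-zero functions on $[n]$, and $P_\infty$ its action on $\ell^2(\Gamma;\mathbb C^D)$. For $0<\varepsilon<M$,
$$\mathbb P\big(\|P_n\|>\|P_\infty\|+\varepsilon\big)\le C_r\,(Md/\varepsilon)^8\log(eM/\varepsilon)\,D/n.\tag{1}$$

## 2. Conventions

Write $Q(u)=\int|\nabla u|^2-\lambda_0|u|^2$ on any cover of $X$. We use two standard facts.

- A Schrödinger operator on a connected noncompact manifold is nonnegative if and only if it annihilates a positive function $h$. Its form is then $\int h^2|\nabla(u/h)|^2$.
- Finite covers and $\mathbb Z$-covers preserve the bottom of the spectrum.

The second fact gives $\lambda_{\rm new}\ge\lambda_0$ when $r\le1$, so assume $r\ge2$.

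A right $\Gamma$-set $\Omega$ gives the cover $(\Omega\times\widetilde X)/\big((x\gamma,z)\sim(x,\gamma z)\big)$. This is $\widetilde X$ for $\Omega=\Gamma$ and $X_n$ for $\Omega=[n]$. A family $(\xi(x))_{x\in\Omega}$ of suitably supported functions on $\widetilde X$ defines a function on the cover by
$$u_\xi(x,z)=\sum_\gamma\xi(x\gamma)(\gamma^{-1}z).$$

We write $\|\cdot\|_2$ for the Hilbert–Schmidt norm of an operator. Other notation is local to each section.

## 3. Proof of Theorem A

Each end acts on the compact core through a function of its holonomy. This function can be very singular at trivial holonomy, which prevents a direct use of (1). We show that the singular part can be deleted at small cost.

### 3.1. Eliminating the ends

Write $X$ as the union of a compact subsurface $X_0$ and cylinders $E_1,\dots,E_m$. Let $p_j$ generate the stabiliser of a lift $\widetilde E_j$. Since $r\ge 2$, the groups $\langle p_j\rangle$ are pairwise nonconjugate maximal cyclic subgroups.

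By §2 there is a positive $p_j$-invariant function $h_j$ on $\widetilde X$ with $\Delta h_j=\lambda_0h_j$. Its restriction to $\widetilde E_j$ descends to a function $h$ on $E_j$.

Choose a relatively compact smooth domain $O\subset\widetilde X$, and $\chi\in C_c^\infty(O)$ whose translates sum to $1$ over $X_0$. Truncate each $E_j$, beyond the image of $O$, to a compact annulus with a Dirichlet condition on its outer circle. All constants below are independent of the truncation. By exhaustion, it suffices to treat the truncated surface.

Integration by parts gives, on every cover,
$$Q(u)=Q_0(u)+\sum_E\int_Eh^2|\nabla(u/h)|^2 .$$
Here $E$ runs over the components above the ends. The form $Q_0$ is local and $H^1$-bounded, lives above $X_0$, and includes a boundary term. On $\widetilde X$, the form remains nonnegative if any *one* term of the sum is removed, because
$$Q(u)-\int_{\widetilde E_j}h^2|\nabla(u/h)|^2=\int_{\widetilde X\setminus\widetilde E_j}h_j^2|\nabla(u/h_j)|^2.\tag{2}$$

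Put $\mathcal V=H_0^1(O)$. The elements $\gamma$ for which $\gamma O$ meets the inner boundary of $\widetilde E_j$ form finitely many cosets $\langle p_j\rangle b$, $b\in B_j$. For $(f_b)\in\mathcal V^{B_j}$, put $f=\sum_bf_b\circ b^{-1}$.

Define the form $N_j(\theta)$ at $(f_b)$ as the minimum of $\int_{E_j}h^2|\nabla v|^2$ over functions $v$ on $\widetilde E_j$ such that:

- $v\circ p_j=e^{i\theta}v$;
- $v=0$ on the outer boundary;
- $v=\sum_ke^{ik\theta}(f/h)\circ p_j^{-k}$ on the inner boundary.

The last sum is itself a competitor, so $0\le N_j(\theta)\le C$.

For $\xi\in\ell^2(\Omega;\mathcal V)$, let $\mathbf Q(\xi)$ be the minimum of $Q(u)$ over $u$ equal to $u_\xi$ above $X_0$. Fourier decomposition along the orbits of $p_j$ gives
$$\mathbf Q=\mathbf Q_0+\sum_j\mathbf B_j^*N_j(U_{p_j})\mathbf B_j,\qquad \mathbf B_j\xi(x)=(\xi(xb))_{b\in B_j}.\tag{3}$$
Here $\mathbf Q_0$ is a fixed polynomial in the $U_\gamma$ with bounded coefficients, and $N_j$ is regarded as a function of $e^{i\theta}$.

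### 3.2. Smoothness away from trivial holonomy

**Lemma 1.** $\|N_j^{(k)}(\theta)\|\le C_k|\theta|^{-k}$ for $0<|\theta|\le\pi$.

*Proof.* Solve $\operatorname{div}(h^{-2}\nabla y)=0$ on $E_j$, with $y=0$ on the inner circle and $y$ a positive constant on the outer circle. Normalise the flux to be $1$. Then $dx=\pm h^{-2}{*dy}$ defines a function $x$ on $\widetilde E_j$ with $x\circ p_j=x+1$.

By Harnack's inequality, $y$ is comparable to a constant on a fixed circle near the inner boundary. Comparison on the intervening collar bounds that constant by a multiple of the flux. Harnack and Schauder estimates then bound $\nabla x$ on fixed compact sets, independently of the truncation. After adding a constant, $x$ is bounded there too.

By the maximum principle, each regular level set of $y$ is a single essential circle. On it, $x$ is a coordinate of period $1$. Also $h^2|\nabla x|^2dA=dx\,dy$. Wirtinger's inequality on these circles and the coarea formula give
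$$\theta^2\int h^2|\nabla x|^2|w|^2\le\int h^2|\nabla w|^2\qquad\text{if }w\circ p_j=e^{i\theta}w .$$

On such functions, consider the forms
$$\mathfrak a_s(w,w')=\int h^2(\nabla w+isw\nabla x)\cdot(\nabla\bar w'-is\bar w'\nabla x).$$
For complex $|s|\le|\theta|/4$, the form $\mathfrak a_s-\mathfrak a_0$ has norm at most $9/16$ relative to $\mathfrak a_0$.

For real $s$, the substitution $v=e^{isx}w$ identifies $N_j(\theta+s)$ with the Dirichlet-to-Neumann form of $\mathfrak a_s$, evaluated on the boundary values of $\sum_ke^{ik\theta}(e^{-isx}f/h)\circ p_j^{-k}$. This function is holomorphic in $s$ and has energy $O(\sum_b\|f_b\|^2)$. By Lax–Milgram, $N_j(\theta+s)$ extends holomorphically to the disc, with a uniform bound. Cauchy's estimates finish the proof. ∎

### 3.3. Deleting low frequencies

Take $\Omega=\Gamma$, and write the sum in (3) as $\mathbf B^*N\mathbf B$. The target of $\mathbf B$ is a direct sum over the cosets $H=\gamma\langle p_j\rangle$, and $N$ acts on each summand by convolution. We have $\mathbf Q\ge0$, and by (2),
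$$\mathbf Q_H:=\mathbf Q-\mathbf B_H^*N\mathbf B_H\ge0 .$$

**Lemma 2.** Let $Y=C\varepsilon^{-11/2}\log(2/\varepsilon)$ with $C$ large. Let $q$ be the projection onto the frequencies $|\theta|\le2/Y$ on every coset. Then $\mathbf Q-\mathbf B^*qN\mathbf B\ge-\varepsilon$.

*Proof.* Put $R=(\mathbf Q+\zeta)^{-1}$, $R_H=(\mathbf Q_H+\zeta)^{-1}$ and $g=\bigoplus_H\mathbf B_HR_H\mathbf B_H^*$. By invariance under the stabiliser of $H$, the operator $g$ acts on each coset by convolution. The resolvent identity gives $(1+gN)\mathbf B_HR=\mathbf B_HR_H$.

Let $\mathcal O$ be the part of $\mathbf BR\mathbf B^*$ between distinct cosets. Set $\mathcal A(\zeta)=(1+gN)\mathcal O(1+Ng)$. For $H\ne H'$,
$$\mathcal A_{HH'}=\mathbf B_HR_H\mathbf B_{H'}^*(1+Ng)=(1+gN)\mathbf B_HR_{H'}\mathbf B_{H'}^*.\tag{4}$$
The function $\mathcal A$ is holomorphic off a fixed interval $[-C,0]$, including at $\infty$. It is $O(\varepsilon^{-3})$ at distance $\gtrsim\varepsilon$ from that interval.

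*Localising $\mathcal A$.* Let $A_H$ be the axis of $\gamma p_j\gamma^{-1}$ in the Cayley tree, and $\pi_H$ the nearest-point projection onto it. The axes of distinct cosets have uniformly bounded overlap. Each term of $\mathbf Q_H$ either has bounded range or is supported near some $A_{H'}$ with $H'\neq H$. Hence one application of $\mathbf Q_H$ moves $\pi_H$ by $O(1)$.

For $H\ne H'$, either $\pi_H(o)\in\pi_H(A_{H'})$ or $\pi_{H'}(o)\in\pi_{H'}(A_H)$. This is seen by projecting $o$ onto the convex hull of the two axes.

Let $w$ be the projection which keeps, on every $H$, the points $y$ with $d(\pi_Hy,\pi_Ho)\le L$. Expand (4) in powers of $1/\zeta$, using its first expression in the first alternative and its second in the other. We find that $(1-w)\mathcal A(1-w)$ vanishes to order at least $cL$ at $\infty$.

Map the complement of $[-C,0]$ conformally onto the unit disc, sending $\infty$ to $0$. The point $\zeta=\varepsilon$ goes to a point of modulus $1-\beta$ with $\beta\asymp\sqrt\varepsilon$. The Schwarz lemma on the disc of radius $1-\beta/2$ gives
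$$\|(1-w)\mathcal A(\varepsilon)(1-w)\|\lesssim\varepsilon^{-3}e^{-c'L\sqrt\varepsilon}.$$
Taking $L=C'\varepsilon^{-1/2}\log(2/\varepsilon)$ makes this smaller than any prescribed constant. Since $w$ keeps $O(L)$ points of each coset, we also have $\|qw\|\lesssim\sqrt{L/Y}$.

*Conclusion.* Fix $\zeta=\varepsilon$. Put $\Sigma=1+N^{1/2}gN^{1/2}$ and $F=N^{1/2}\Sigma^{-1/2}$. Both commute with $q$, and $1\le\Sigma\lesssim1/\varepsilon$. Separating diagonal and off-diagonal blocks gives
$$N^{1/2}\mathbf BR\mathbf B^*N^{1/2}=1-\Sigma^{-1/2}(1-F^*\mathcal AF)\Sigma^{-1/2}.$$
We have $\|F\|\lesssim1$ and $\|\mathcal AF\|=\|(1+gN)\mathcal ON^{1/2}\Sigma^{1/2}\|\lesssim\varepsilon^{-5/2}$. Write
$$\mathcal A=w\mathcal A+\mathcal Aw-w\mathcal Aw+(1-w)\mathcal A(1-w).$$
Then
$$\|qF^*\mathcal AFq\|\le C\sqrt{L/Y}\,\varepsilon^{-5/2}+C(L/Y)\varepsilon^{-3}+\tfrac12\le1 .$$
Thus $qN^{1/2}\mathbf BR\mathbf B^*N^{1/2}q\le1$, which is equivalent to the assertion. ∎

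### 3.4. End of the proof

Let $\psi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. By Lemma 1, the $k$-th derivative of $(1-\psi(Y\theta))N_j(\theta)$ is $O_k(Y^k)$.

Fix $\delta'>0$. By Jackson's theorem, this function is within $c\varepsilon$ of a self-adjoint trigonometric polynomial of degree $O(Y\varepsilon^{-\delta'})$. Substitute these polynomials for the $N_j$ in (3). The result is a polynomial $P$ of degree $O(Y\varepsilon^{-\delta'})$ with three properties:

- $\|P\|\le C_0$ in every unitary representation;
- $P\le\mathbf Q+\varepsilon$ for $\Omega=[n]$;
- $P\ge-2\varepsilon$ for $\Omega=\Gamma$, by Lemma 2.

Suppose $\lambda_{\rm new}<\lambda_0-C_1\varepsilon$, and let $u$ be a corresponding normalised new eigenfunction. The family $\xi(x)=\chi\,u(x,\cdot)$ has mean zero, and $\mathbf Q(\xi)\le-C_1\varepsilon$. Interior regularity gives $\sum_x\|\xi(x)\|_{H^k}^2\le C_k$ for all $k$.

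By Weyl's law, projecting $\xi$ onto the first $D=O(\varepsilon^{-\delta'})$ Dirichlet eigenfunctions of $O$ changes it by at most $\varepsilon$. Let $P^D$ be the compression of $P$ to this $D$-dimensional coefficient space. If $C_1$ is large, $P^D_n$ has an eigenvalue below $-3\varepsilon$, whereas $P_\infty^D\ge-2\varepsilon$.

By (1) applied to $C_0-P^D$, this has probability
$$\lesssim(Y\varepsilon^{-1-\delta'})^8\log(2/\varepsilon)\,\varepsilon^{-\delta'}n^{-1}\lesssim\varepsilon^{-52-10\delta'}n^{-1}.$$
Rescaling $\varepsilon$ proves Theorem A. ∎

## 4. Proof of Theorem C

We lower $t$ from a large constant $t_0$, keeping four statistics of the resolvent under control. Estimates are uniform in $0<t\le t_0$. Write $T=T_t$, and $e_x^*$ for evaluation at $x$.

### 4.1. The tree

Integrating the hypothesis and using $T_t-T_{t+u}\ge0$ gives
$$\|T_t(v,w)-T_{t+u}(v,w)\|\lesssim\sqrt u.\tag{5}$$
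So the entries of $T$ are bounded. Also $T\ge c$, because $H$ is bounded. The operator $g=(a_0+t)^{-1}\le T(o,o)$ is bounded as well.

The identity $Te_x=e_xg-\sum_sTe_{xs}a_s^*g$ and the Hilbert–Schmidt assumption give
$$\sum_y\|T(y,x)\|^2\lesssim1+\max_v\|Te_v\|^2\lesssim t^{-1/2}.\tag{6}$$

Restrict $H+t$ to the half-tree of words beginning with $s$, and let $m_s$ be the $(s,s)$ entry of its inverse. Then $m_s=T(s,s)-T(s,o)T(o,o)^{-1}T(o,s)$, so $m_s$ is bounded and $\frac12$-Hölder in $t$. Put $M_s=-a_sm_s$, and $M_w=M_{s_1}\cdots M_{s_k}$ for a reduced word $w=s_1\cdots s_k$. Then $T(o,w)=T(o,o)M_w$.

Apply (6) at $t+u$ and (5) with $u=cy^2$. This shows that $O(y^{-3})$ words satisfy $\|M_w\|>y$. By (5) and polynomial approximation of $T_{t+u}$, we have $\|M_w\|\to0$ uniformly as $|w|\to\infty$. With submultiplicativity, we obtain $\vartheta<1$ such that
$$\sum_w\|M_w\|^2\lesssim t^{-1/2},\qquad\sum_{|w|=\ell}\|M_w\|^4\xrightarrow[\ell\to\infty]{}0,\qquad\|M_w\|\lesssim\vartheta^{|w|}.\tag{7}$$

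A *model* is a disjoint union of copies of $\Gamma$ and at most one graph $\langle\gamma\rangle\backslash\Gamma$. By Floquet theory, $H\ge0$ on the latter graph, and its resolvent has entries $\sum_kT(v,\gamma^kw)$. By (5) and (7), these are bounded and equicontinuous in $t$, uniformly in $\gamma$. We write $T$ for the resolvent of any model.

For a directed edge $\alpha=(x,s)$ from $x$ to $xs$, define the Hilbert–Schmidt operator
$$I_\alpha=a_s(e_{xs}^*+m_sa_s^*e_x^*).$$
Schur's formula gives $m_s^{-1}=a_0+t-\sum_{s'\ne s^{-1}}a_{s'}m_{s'}a_{s'}^*$. The same formula with the full sum gives $T(o,o)^{-1}$. Hence, on every Schreier graph,
$$I_\alpha=M_s\Big(\sum_{s'\ne s^{-1}}I_{(xs,s')}-e_{xs}^*(H+t)\Big),\qquad e_x^*=T(o,o)\Big(e_x^*(H+t)-\sum_sI_{(x,s)}\Big).\tag{8}$$

Iterating $\ell$ times expresses $I_\alpha$ as $\sum_\pi M_\pi I_{\alpha_\pi}$ plus a bounded combination of terms $e_v^*(H+t)$. Here $\pi$ runs over the non-backtracking paths of $\ell+1$ edges starting with $\alpha$. The edge $\alpha_\pi$ is the last edge of $\pi$, and $M_\pi$ is the product along the first $\ell$ edges.

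Suppose $\alpha$ leads into a half-tree of a model. Restricting the equation to that half-tree gives
$$I_\alpha Tf=a_s\big((H_{\rm half}+t)^{-1}f|_{\rm half}\big)(xs).\tag{9}$$
In particular, $I_\alpha TI_\alpha^*=a_sm_sa_s^*$. Call two edges of a tree *diverging* if they end distinct non-backtracking paths of equal length from one vertex. For diverging $\alpha,\beta$, (9) gives $I_\alpha TI_\beta^*=0$.

### 4.2. The controlled quantities

Fix $0<c_0<1/100$, and put
$$N=n^{c_0},\qquad\chi=(n/N^{16})^{1/3},\qquad\Lambda=\frac1{N^3\chi},\qquad\kappa=\frac{N^3\chi}n=N^{-7}\Lambda^2 .$$
We consider $\chi^{-2}\le t\le t_0$.

Constants are chosen in the order $t_0,\ell_0,J,\ell,\tau,h,R$, with $\tau,h$ small and the others large. Choose $\ell_0$ so that $\sum_\pi\|M_\pi\|^4\le1/4$ after $\ell_0$ iterations, and put $\ell_1=2\ell_0+2$. Implied constants do not depend on $\tau,h,R$, except in vertex counts, probabilities, and errors of order $1/n$ or $N/n$.

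For an action $\sigma$ on $[n]$, let $\widehat H$ equal $H$ on mean-zero functions and $a_0$ on constants. We write $\widehat H+t>0$ to mean positive and invertible, and then put $G=G_t=(\widehat H+t)^{-1}$ and $Y=\max_x\|Ge_x\|$. Arguing as for (6) in the last estimate, we have
$$\sum_yG^k(y,x)=g^k,\qquad(H+t)G=1+O(1/n)\text{ entrywise},\qquad\sum_y\|G(y,x)\|^2\lesssim Y^2.\tag{10}$$

Define
$$E_\alpha=I_\alpha GI_\alpha^*-a_sm_sa_s^*,\qquad E_{\alpha\beta}=I_\alpha GI_\beta^*,\qquad\mathcal D_x=\big(G(xv,xw)-T(v,w)\big)_{|v|,|w|\le\ell_1}.$$
The four statistics are
$$A=\max_x\|(G_t-G_{t+h})(x,x)\|,\qquad B=\frac1n\sum_\alpha\|I_\alpha G\|_2^2,$$
$$V=\frac1n\sum_x\|\mathcal D_x\|^2,\qquad\bar E=\Big(\frac1n\sum_xE_{(x,s)}\Big)_{s\in S}.$$
Put
$$F_t=\max\Big(\frac{10A}\tau,\ \frac B{N\chi},\ \frac V{\Lambda^2},\ \frac{N\|\bar E\|_2}\Lambda\Big),$$
and $F_t=\infty$ unless $\widehat H+t>0$.

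Let $\mathcal G$ be the event that every ball of radius $R$ contains at most one cycle. Call a vertex *tree-like* if its $4R$-ball is a tree. A fixed labelled graph with $v$ vertices and $e$ edges has $O(n^{v-e})$ copies in expectation. So $\mathbb P(\mathcal G^c)=O(1/n)$, and the number of non-tree-like vertices has bounded moments of every order. That number is at most $N$ outside probability $O(n^{-30})$.

**Proposition 3.** For each $t\in[\chi^{-2},t_0]$, we have $\mathbb P(\mathcal G,\ 1<F_t\le2)=O(n^{-20})$, uniformly in $t$.

*Proof of Theorem C from Proposition 3.* At $t=t_0$, the Neumann series gives $\|\mathcal D_x\|\lesssim(C/t_0)^k+1/n$ whenever the $k$-ball at $x$ is a tree. That ball fails to be a tree with probability $O((2r)^{2k}/n)$. For large $t_0$, therefore, $V$ and $\|\bar E\|_2$ have expectation $O(1/n)$. Also $A\le h$ and $B=O(1)$. So $F_{t_0}\le1$ a.a.s.

If $F_t\le1$, then (8) and (10) give $Y\lesssim n$ and $\|G\|\lesssim n^{3/2}$. Lowering $t$ by at most $n^{-10}$ then preserves positivity. It changes $G$ by $O(n^{-7})$, and $m_s$ and the entries of $T$ by $O(n^{-5})$. So $F$ remains at most $2$.

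A union bound over a grid of mesh $n^{-10}$ now gives $F_{\chi^{-2}}\le1$ a.a.s. Finally, $\chi^{-2}=n^{-2/3+32c_0/3}$, and $c_0$ is arbitrarily small. ∎

The rest of this section proves Proposition 3.

### 4.3. Switchings

Call $\sigma$ *controlled* if $\sigma\in\mathcal G$, $\widehat H+t>0$ and $A\le\tau$. In that case $G_t-G_{t+h}\ge0$ has all entries of norm at most $\tau$. Moreover, $G_{t+h}$ is within $h$ of a polynomial in $\widehat H$ of degree at most $R/2$. Thus both $G_t$ and $G_{t+h}$ have the following *locality* properties:

- Entries between vertices at distance greater than $R/2$ are $O(\tau)$.
- Entries within distance $R/4$ of a vertex $x_0$ are within $O(\tau)$ of those of $T_t$ on the *model at $x_0$*. This model is the $R$-ball at $x_0$ completed by half-trees.

In particular, all entries are bounded.

To *switch* two edges with the same label is to exchange their heads. Let $\sigma$ be controlled. Take $k\le J$ edges $\alpha_i=(x_i,s_i)$ within distance $R/8$ of $x_0$. Assume that in the model at $x_0$ they lead into disjoint half-trees containing none of the $x_j$. Take edges $\varphi_i=(z_i,s_i)$ such that the $R$-balls at $x_0,z_1,\dots,z_k$ are disjoint and those at the $z_i$ are trees.

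Switch each $\alpha_i$ with $\varphi_i$, and mark the resulting objects with primes. Then $\widehat H'=\widehat H+\Xi$, where $\|\Xi\|_2\lesssim1$ and $\Xi$ is supported on the set $W$ of the $4k$ endpoints. The same operation turns the union of the $k+1$ models into another model.

Let $W^+$ be $W$ together with the endpoints of at most one more edge within distance $R/8$ of $x_0$. Put $\mathcal D=G-T$ on $W^+$, so that $\mathcal D=O(\tau)$. A subscript $W$ denotes restriction to $W$.

**Lemma 4.** We have $\widehat H'+t>0$ and $G'=\Theta G$, where $\Theta=1-G'\Xi$. With $\Theta_0=1-T'\Xi$:

1. $\|\mathcal D'_W\|\lesssim\|\mathcal D_W\|$, $\|\mathcal D'\|\lesssim\|\mathcal D\|$, and $\|G'(y,W)\|\lesssim\|G(y,W)\|$ for all $y$.
2. On $W^+$, $\Theta=\Theta_0-\mathcal D'\Xi$ and $\mathcal D'=\Theta\mathcal D\Theta_0^*$.
3. If $\beta$ and $\beta'$ lead into the same unchanged half-tree before and after switching, then $I_{\beta'}\Theta_0=I_\beta$.

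The same holds with $G_{t+h}$ in place of $G$, keeping $T=T_t$.

*Proof.* The Schur complement of $\widehat H'+t$ onto $W$ is
$$G_W^{-1}+\Xi=T_W^{-1}+\Xi+O(\|\mathcal D_W\|)=(T_W')^{-1}+O(\|\mathcal D_W\|)\ge c.$$
This and the same computation on $W^+$ give positivity and the first two bounds. The third bound follows from $G'=G(1-\Xi G')$.

For the restrictions to $W^+$, we have $T'^{-1}-G'^{-1}=T^{-1}-G^{-1}$, which gives part 2. Finally, (9) gives $I_{\beta'}T'=I_\beta T$. Multiplying on the right by $H+t$ gives part 3. ∎

### 4.4. Uniform bounds

For $u\in\{0,h\}$, put $\Psi=(G_tG_{t+u})^{1/2}$ and $Z_\alpha=\|I_\alpha\Psi\|$. Let $Z$ be the largest of the $Z_\alpha$, and $Z_0$ the $\lceil n/N\rceil$-th largest.

**Lemma 5.** Outside an event of probability $O(n^{-30})$, every controlled $\sigma$ satisfies $\max_x\|e_x^*\Psi\|\lesssim1+Z_0$.

*Proof.* We may assume that at most $N$ vertices are not tree-like. Since $\|(H+t)\Psi\|\lesssim1$, (8) gives $\|e_x^*\Psi\|\lesssim1+Z$. At an edge attaining $Z$, with tail $x_0$, it gives
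$$Z\le C_\ell+\sum_\pi\|M_\pi\|Z_{\alpha_\pi}.$$

Put $J=\lceil31/c_0\rceil$. Choose $\theta=\theta(\ell)>0$ with $\theta\sum_\pi\|M_\pi\|\le1/4$. It suffices to bound the probability that $Z\ge\max(4C_\ell,2Z_0/\theta,1)$. On this event, (7) shows that at least $c\vartheta^{-\ell}$ paths satisfy $Z_{\alpha_\pi}\ge\theta Z$.

The model at $x_0$ has at most one cycle. So all but at most two of the paths end in an edge pointing away from that cycle, or away from $x_0$ if there is no cycle. Each edge ends at most two paths. A nested chain of the corresponding half-trees has at most $2\ell+2$ members. For large $\ell$ we can therefore choose $J$ such edges $\alpha_i=(x_i,s_i)$ with disjoint half-trees and $Z_{\alpha_i}\ge\theta Z$.

Switch them with edges $(z_i,s_i)$ as in §4.3. There are at least $(n/2)^J$ choices of the $z_i$. We have $\Psi'^2=\Theta_t\Psi^2\Theta_{t+u}^*$. Lemma 4 and locality therefore give
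$$(Z'_{(z_i,s_i)})^2\ge(\theta^2-C\tau)Z^2,\qquad(Z'_\beta)^2\le Z_\beta^2+C\tau Z^2,$$
the second for every $\beta$ at distance greater than $R$ from $W$. Take $\tau$ small compared with $\theta^2$. Then the edges $(z_i,s_i)$ are among the $2n/N$ edges with largest $Z'$ in $\sigma'$.

Now count backwards. Given $\sigma'$, there are at most $(2n/N)^J$ choices for those edges. There are $O(n)$ choices for $(x_1,\dots,x_J)$, since these vertices remain within distance $2\ell$ of one another in $\sigma'$. These data determine $\sigma$. The probability is therefore $O(nN^{-J})=O(n^{-30})$. ∎

Suppose $\sigma\in\mathcal G$, $F_t\le10$, and at most $N$ vertices are not tree-like. For $u=0$, we have $Z_0^2\le NB\le10N^2\chi$.

For $u=h$, note that all but $o(n/N)$ vertices are tree-like and satisfy $\|\mathcal D_x\|\le\sqrt h$. At these vertices $(G_t-G_{t+h})(x,x)=O(\sqrt h)$, by (5) and the polynomial approximation of $G_{t+h}$. Since $G_t-G_{t+h}=h\Psi^2$, it follows that $hZ_0^2\lesssim\sqrt h$.

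Call such a $\sigma$ *regular* if in addition
$$A\le C\sqrt h,\qquad Y^2\le N^3\chi .$$
For a suitable $C$, Lemma 5 gives
$$\mathbb P(\mathcal G,\ F_t\le10,\ \sigma\text{ not regular})=O(n^{-30}).\tag{11}$$

### 4.5. Sets that are almost invariant under switching

From now on we switch a single pair $\alpha=(x,s)$, $\varphi=(z,s)$. Call this switching *admissible* if the $3R$-balls at $x$ and $z$ are disjoint trees both before and after it. We then call $\sigma'$ a *neighbour* of $\sigma$.

Admissible switching is an involution on triples $(\sigma,x,z)$, and it preserves $\mathcal G$. For regular $\sigma$, all but a fraction $O(N/n)$ of the pairs $(x,z)$ are admissible.

Use $G'-G=-G'\Xi G$, Lemma 4(1), (10), and the formula for $\Psi'^2$ above. A neighbour of a regular $\sigma$ satisfies
$$A'\lesssim A,\quad Y'\lesssim Y,\quad|\sqrt{B'}-\sqrt B|\lesssim Y^2/\sqrt n,\quad|V'-V|+\|\bar E'-\bar E\|_2\lesssim\kappa.\tag{12}$$
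For the third bound, the column operator $(I_\beta G')_\beta$ differs from $(I_\beta G)_\beta$ by $O(Y^2)$ in Hilbert–Schmidt norm. For the fourth, sum the inequality $\|(G'-G)(y,y')\|\lesssim\|G(y,W)\|\|G(y',W)\|$ over pairs at bounded distance. Choose $h$ so small that $A,A'\le\tau/20$.

Let $\beta$ diverge from $\alpha$, at a fixed relative position within distance $2\ell_1+2$ of $x$. For controlled $\sigma$ and an admissible switching, Lemma 4 gives the following estimates in Hilbert–Schmidt norm. On the left, $\alpha$ means the edge $(x,s)$ of $\sigma'$.
$$\begin{aligned}E'_\alpha&=E_\varphi+O(\|\mathcal D\|^2),&E'_{\alpha\beta}&=E_{\varphi\beta}+O(\|\mathcal D_W\|\|\mathcal D\|),\\E'_\beta&=E_\beta+O(\|\mathcal D\|^2),&I_\alpha G'^2I_\beta^*&=I_\varphi G^2I_\beta^*+O(\|\mathcal D\|Y^2).\end{aligned}\tag{13}$$

For regular configurations and their neighbours, (10) gives three averaging facts:

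- The averages of $E_{\varphi\beta}$ and $I_\varphi G^2I_\beta^*$ over all $z$ are $O(1/n)$.
- The average of $\|E_{\varphi\beta}\|_2^2$ over $z$ is $O(\kappa)$.
- The sum of $\|\mathcal D_W\|^2$ over admissible $(x,z)$ is $O(n^2\Lambda^2)$. The same holds for $\|\mathcal D\|^2$ if $\beta$ lies within distance $\ell_1$ of $x$.

For a set $\mathcal C$ of configurations, let $\partial\mathcal C$ be the set of its neighbours outside $\mathcal C$. Let $\mathcal B\subset\mathcal R$ be sets of regular configurations with $\mathbb P(\mathcal B)\ge n^{-25}$, and let $L\ge N$. Put
$$\mathcal B_0=\mathcal B,\qquad\mathcal B_{j+1}=(\mathcal B_j\cup\partial\mathcal B_j)\cap\mathcal R.$$
Suppose $\mathbb P(\partial\mathcal B_j\setminus\mathcal R)\le\mathbb P(\mathcal B)/L$ for all $j\le L$. The sets $\mathcal B_j$ grow by a total factor of at most $n^{25}$. So some $\mathcal C=\mathcal B_j$ with $j\le L$ satisfies
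$$|\partial\mathcal C|\le\eta|\mathcal C|,\qquad\eta=O(\log n/L).\tag{14}$$

Write $\mathbf E$ for the average over $\sigma\in\mathcal C$ and $x,z\in[n]$. For any function $f$, the involution gives
$$\mathbf E[1_{\rm adm}f(\sigma,x)]=\mathbf E[1_{\rm adm}f(\sigma',x)]+\frac1{n^2|\mathcal C|}\sum\big(f(\sigma',x)-f(\sigma,x)\big).\tag{15}$$
The sum is over admissible triples with $\sigma\in\partial\mathcal C$ and $\sigma'\in\mathcal C$. By (14) it carries a factor $\eta$, and (13) applies to its terms. If $f\ge0$ and only an upper bound is needed, the terms $-f(\sigma,x)$ can be dropped.

### 4.6. The variance

We claim that
$$\mathbb P(\sigma\text{ regular},\ F_t\le5,\ V\ge\Lambda^2/2)<n^{-25}.\tag{16}$$
Suppose not. Take this event as $\mathcal B$, all regular configurations as $\mathcal R$, and $L=N$. By (12), every configuration reached has $F_t\le6$ and $V\ge\Lambda^2/4$. By (11) we obtain $\mathcal C$ as in (14), with $\eta=o(1)$.

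Let $\alpha,\beta$ be as in (13). By (13) and (15),
$$\mathbf E\|E_{\alpha\beta}\|_2^2\lesssim\kappa+\tau^2\Lambda^2.\tag{17}$$
Suppose also that $\beta$ is within distance $\ell_1$ of $x$, and let $M,\widetilde M$ be fixed bounded operators. Switching replaces $E_\alpha$ by $E_\varphi$, whose average over $z$ is $\bar E_s=O(\Lambda/N)$. Therefore
$$\big|\mathbf E\langle ME_\alpha M^*,\widetilde ME_\beta\widetilde M^*\rangle_{\rm HS}\big|\lesssim(N^{-1}+\tau+\eta)\Lambda^2.\tag{18}$$

Near a tree-like vertex, (10) shows that $G-T$ solves the homogeneous equation in each variable, up to $O(1/n)$. Iterating (8) $\ell_0$ times gives
$$E_\alpha=\sum_\pi M_\pi E_{\alpha_\pi}M_\pi^*+\sum_{\pi\ne\pi'}M_\pi E_{\alpha_\pi\alpha_{\pi'}}M_{\pi'}^*+O(1/n).\tag{19}$$
Let $v=\max_s\mathbf E\|E_{(x,s)}\|_2^2$. Squaring (19) and using (17) and (18), we get
$$v\le2\sum_\pi\|M_\pi\|^4\,v+C\tau\Lambda^2\le v/2+C\tau\Lambda^2.$$

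Finally, iterate (8) until all paths leave the $\ell_1$-ball at a tree-like vertex $x$. Up to $O(1/n)$, this expresses $\mathcal D_x$ as a bounded combination of the $E_\alpha$ and $E_{\alpha\beta}$ on the outgoing edges of that ball. Hence $\mathbf EV\lesssim\tau\Lambda^2$. For small $\tau$ this contradicts $V\ge\Lambda^2/4$, and (16) follows.

### 4.7. The two averages

Let $\mathcal R$ now be the set of regular configurations with $V<\Lambda^2/2$. By (11) and (16), it remains to show that each of the events
$$\mathcal R\cap\{F_t\le2,\ B\ge N\chi\},\qquad\mathcal R\cap\{F_t\le2,\ \|\bar E\|_2\ge\Lambda/N\}$$
has probability less than $n^{-20}$. Suppose one does not. Take it as $\mathcal B$, with $L=N^4\chi$.

By (12), $L+1$ switchings change $\sqrt B$ by $O(\sqrt\chi/N)$ and $\bar E$ by $O(N^{-6}\Lambda)$. So all configurations reached have $F_t\le3$. Those outside $\mathcal R$ have total probability $O(n^{-25})$, by (11) and (16). We obtain $\mathcal C$ as in (14), with $\eta=o(\Lambda)$. Throughout $\mathcal C$ we have $B\ge N\chi/2$ in the first case, and $\|\bar E\|_2\ge\Lambda/2N$ in the second.

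By (7) and iteration, in operator or Hilbert–Schmidt norm,
$$P_s=M_s\Big(\sum_{s'\ne s^{-1}}P_{s'}\Big)M_s^*+C_s\ \ (s\in S)\quad\Longrightarrow\quad\max_s\|P_s\|\lesssim\chi\max_s\|C_s\|.\tag{20}$$

*First case.* By (8), (10) and the boundedness of the entries of $G$,
$$I_\alpha G^2I_\alpha^*=M_s\Big(\sum_{\beta_1,\beta_2}I_{\beta_1}G^2I_{\beta_2}^*+O(1)\Big)M_s^*,\tag{21}$$
where $\beta_1,\beta_2$ run over the non-backtracking successors of $\alpha$. For $\beta_1\ne\beta_2$, (13) and (15) give
$$\|\mathbf E\,I_{\beta_1}G^2I_{\beta_2}^*\|\lesssim1/n+(\Lambda+\eta+N/n)N^3\chi\lesssim1 .$$
By (20), $\|\mathbf E\,I_\alpha G^2I_\alpha^*\|\lesssim\chi$. Since $M_s$ is Hilbert–Schmidt, taking the trace of the average of (21) gives $\mathbf EB\lesssim\chi$. This contradicts $B\ge N\chi/2$.

*Second case.* Average the one-step version of (19) over $x$ and apply (20). This gives
$$\bar E=\mathcal L\bar X+O(\chi N/n).$$
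Here $\mathcal L$ is a deterministic linear map of norm $O(\chi)$. The array $\bar X$ consists of the averages of $E_{\alpha\beta}$ for distinct edges $\alpha,\beta$ with a common tail.

Up to $O(\chi\Lambda/n)$, then, $\|\bar E\|_2^2$ is a bounded sum of averages of functions
$$f(\sigma,x)=\langle\Phi(\sigma),E_{\alpha\beta}\rangle_{\rm HS},$$
where $\Phi$ is a component of $\mathcal L^*\bar E$. We have $\|\Phi\|_2\lesssim\chi\Lambda/N=N^{-4}$. By (12), one switching changes $\Phi$ by $O(\chi\kappa)$. So (13) and (15) give
$$\mathbf E\|\bar E\|_2^2\lesssim N^{-4}(\Lambda^2+\eta\Lambda+N/n)+\chi\kappa\Lambda\lesssim N^{-4}\Lambda^2 .$$
This contradicts $\|\bar E\|_2\ge\Lambda/2N$. Proposition 3, and with it Theorem C, is proved. ∎

## 5. Proof of Theorem B

### 5.1. Reduction to an operator on the tree

The surface $X$ is a compact core with funnels attached. Each funnel has metric $d\rho^2+j^2dx^2$, where $x\in\mathbb R/\mathbb Z$ and $j\gtrsim e^\rho$.

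By $(*)$ and IMS localisation, there are a nonzero $W\in C_c^\infty(X)$ with $W\ge0$, and a weight $\omega=ce^{-\rho/2}$, such that $\Delta-\lambda_0+W-\omega\ge0$. Let $h$ be a positive solution of this operator. Substitute $u=hv$ and put $d\mu=h^2d\mathrm{vol}$. On every cover the form $Q$ becomes
$$Q(v)=A(v)-\int W|v|^2d\mu,\qquad A(v)=\int\big(|\nabla v|^2+\omega|v|^2\big)d\mu.$$
Let $\mathcal E(U)$ be the completion of $C_c^\infty(U)$ under $A$.

All cutoffs $\zeta$ below depend only on $x$ far out in the funnels. Therefore
$$|\nabla\zeta|^2\lesssim\omega,\qquad\int|\nabla\zeta|^2\omega^{-1}d\mathrm{vol}<\infty,\tag{22}$$
where the integral is over finitely many fundamental domains. In particular, multiplication by $\zeta$ is bounded on $\mathcal E$.

Cut $X$ into a disc along $r$ disjoint proper lines that are radial in the funnels. Thicken them to disjoint strips which, far out, are sectors in $x$. Make the strips so thin on $\operatorname{supp}W$ that $Q\ge A/2$ on $\mathcal E(\text{strip})$, by Poincaré's inequality.

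Let $U\subset\widetilde X$ be one component of the complement of the lifted strips, together with its $2r$ adjacent strips. Take $S$ to be the dual set of generators. Then $U$ meets only the translates $sU$, $s\in S$, each in one strip.

Let $\mathcal H\subset\mathcal E(U)$ consist of the functions that are $Q$-orthogonal to $\mathcal E(\text{strip})$ for each of these strips. Coercivity on the strips gives a bounded projection $\mathcal E(U)\to\mathcal H$. The formula $\langle H\xi,\xi\rangle=Q(u_\xi)$ defines an operator $H=a_0+\sum_sa_sU_s$, which is nonnegative on $\ell^2(\Gamma;\mathcal H)$.

Fix a cutoff $\zeta_0$ supported in $U$ and equal to $1$ near its central piece. For $v$ on a cover, let $(\Pi v)(x)$ be the projection of $\zeta_0v(x,\cdot)$ to $\mathcal H$. The difference $v-u_{\Pi v}$ belongs to $\mathcal E(\text{strips})$. Hence
$$Q(v)\ge\langle H\Pi v,\Pi v\rangle,\qquad\|\Pi v\|^2\lesssim A(v),\qquad\Pi u_\xi=\xi,\qquad A(u_\xi)\lesssim\|\xi\|^2.\tag{23}$$

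Suppose Theorem C applies to $H$, and put $t=n^{-2/3+\delta/2}$. If $v$ is new, then $\Pi v$ has mean zero. So a.a.s. every new $v$ satisfies
$$Q(v)\ge-CtA(v)=-Ct\Big(Q(v)+\int W|v|^2d\mu\Big).$$
This gives $Q(v)\ge-C't\|u\|_{L^2}^2$, which proves Theorem B. It remains to verify the two other hypotheses of Theorem C.

### 5.2. The coefficients are Hilbert–Schmidt

Let $\xi\in\mathcal H$, and let $\xi'$ be the $s$-translate of another element of $\mathcal H$. On their common strip both are $Q$-harmonic, and they vanish on opposite sides. Let $\zeta$ pass from $0$ to $1$ across the strip, with $\operatorname{supp}\nabla\zeta$ at positive distance from the sides. Green's formula gives
$$Q(\xi,\xi')=\pm\int\nabla\zeta\cdot\big(\xi\nabla\bar\xi'-\bar\xi'\nabla\xi\big)d\mu .$$

In the strip, $h\xi$ is a $\lambda_0$-eigenfunction. The mean value inequality on $\widetilde X$ therefore gives $|h\xi(z)|^2\lesssim\omega(z)^{-1}A(\xi)$ on $\operatorname{supp}\nabla\zeta$. By (22), the map $\xi\mapsto|\nabla\zeta|\xi\in L^2(\mu)$ is Hilbert–Schmidt. The same holds for $\xi'$. So $a_s$ is Hilbert–Schmidt.

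### 5.3. The square-root bound

Work on $\widetilde X$ with $0<t\le1$. Let $R_t$ be the solution operator of the coercive form $Q+tA$, with sources paired by $\mu$. It preserves positivity.

Choose $f\in C_c^\infty(\widetilde X)$ with $f\ge0$, whose translates $f_\gamma$ sum to $W$. Put
$$v_\gamma=R_tf_\gamma,\qquad k(\gamma)=\int f_\gamma v_o\,d\mu .$$
Then $k(\gamma)=k(\gamma^{-1})\le k(o)$. Comparison with a local Dirichlet problem gives $v_o\gtrsim1$ on fixed compact sets. Harnack's inequality then gives $v_o\asymp k(\gamma)$ near $\operatorname{supp}f_\gamma$, uniformly in $t$ and $\gamma$.

**Step 1: $k(o)$ is bounded as $t\to0$.** Suppose not. The functions $w_t=v_o/k(o)$ satisfy $Q(w_t)\le1/k(o)\to0$. A subsequence converges locally to a positive $Q$-harmonic function $\phi$ with $\int f\phi\,d\mu=1$.

For any positive $Q$-harmonic $\phi_1$, we have $Q(w_t)\ge\int\phi_1^2|\nabla(w_t/\phi_1)|^2d\mu$. So $\phi/\phi_1$ is constant. In particular, $\phi\circ\gamma=c_\gamma\phi$, where $c_\gamma=\lim k(\gamma)/k(o)\le1$. Since $c_\gamma c_{\gamma^{-1}}=1$, the function $\phi$ is $\Gamma$-invariant.

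For compactly supported $w$, put $\hat w(\gamma)=\int f_\gamma w\,d\mu$. Transience of the Cayley tree and Poincaré's inequality for $w/\phi$ give
$$|\hat w(o)|^2\lesssim\sum_{\gamma,s}|\hat w(\gamma)-\hat w(\gamma s)|^2\lesssim Q(w).$$
This extends to $\mathcal E(\widetilde X)$ by density, and contradicts $\hat w_t(o)=1$.

**Step 2: $\int Wv_o^2\,d\mu\lesssim t^{-1/2}$.** By Step 1, $v_o\gtrsim k(\alpha)v_\alpha$ on $\operatorname{supp}f_\alpha$. The maximum principle extends this to all of $\widetilde X$. Therefore
$$k(\alpha\beta)\gtrsim k(\alpha)k(\beta).\tag{24}$$
Also
$$-\partial_tk(\gamma)=A(v_\gamma,v_o)\ge\tfrac12\int Wv_\gamma v_o\,d\mu\gtrsim\sum_\beta k(\beta)k(\gamma^{-1}\beta).$$
Put $\eta(t)=\sum_\gamma k(\gamma)^2$, which is comparable to the finite integral $\int Wv_o^2\,d\mu$. Then
$$-\eta'\gtrsim\sum_{\gamma,\beta}k(\gamma)k(\beta)k(\gamma^{-1}\beta).$$

Keep only the pairs $\gamma=w_1^{-1}w_2$, $\beta=w_1^{-1}w_3$, where the reduced words $w_1,w_2,w_3$ begin with three fixed distinct letters. Distinct triples give distinct pairs. By (24), each such term is $\gtrsim\prod_ik(w_i)^2$. By (24) again, the words beginning with a given letter carry a fixed proportion of $\eta$. Thus $-\eta'\gtrsim\eta^3$, and integration gives $\eta(t)\lesssim t^{-1/2}$.

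**Step 3: transfer to $T_t$.** Let $g$ have norm $1$ in $L^2(\mu)$, and put $w=R_t(W^{1/2}g)$. Apply Harnack's inequality with an $L^2$ source to $R_t(W^{1/2}|g|)$, and use Step 2:
$$\sup_{\operatorname{supp}W}|w|\lesssim1+\sup_\gamma\int v_\gamma W^{1/2}|g|\,d\mu\lesssim t^{-1/4}.\tag{25}$$

Next, suppose $\psi\in\mathcal E(\widetilde X)$ solves $A\psi=f_1$ with $|f_1|\le W$. By comparison, $|\psi|$ is at most the lift of $\phi_0=A^{-1}W\in\mathcal E(X)$. Caccioppoli's identity and (22) give
$$A(\zeta_0\psi)\lesssim\int_X(W\phi_0+\omega\phi_0^2)\,d\mu<\infty .$$
Since $(1+t)w=A^{-1}(W^{1/2}g)+A^{-1}(Ww)$, this and (25) give $A(\zeta_0w)\lesssim t^{-1/2}$.

Fix a unit vector $\xi\in\mathcal H$, and put $l(v)=\langle(\Pi v)(o),\xi\rangle$. Then $|l(w)|\lesssim t^{-1/4}$. Define
$$p(t)=\max_v\big(2\operatorname{Re}l(v)-Q(v)-tA(v)\big),$$
and let $y_t$ be the maximiser. We have $l(w)=\int W^{1/2}g\,\bar y_t\,d\mu$ for every $g$, so $\int W|y_t|^2d\mu\lesssim t^{-1/2}$. The identity $(1+t)A(y_t)=l(y_t)+\int W|y_t|^2d\mu$ then gives
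$$-p'(t)=A(y_t)\lesssim t^{-1/2}.$$

By (23), $p(Ct)\le\langle T_t(o,o)\xi,\xi\rangle\le p(t/C)$. For small $t$ it follows that
$$\tfrac t2\,T_t^2(o,o)\le T_{t/2}(o,o)-T_t(o,o)\lesssim\sqrt t .$$
For $t$ bounded below, the required estimate follows from $\|T_t^2\|\le t^{-2}$. All hypotheses of Theorem C hold, and Theorem B is proved. ∎
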